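\documentclass[12pt]{article}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{claim}{Claim}
\newtheorem{subclaim}{Subclaim}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\dist}{dist}

\title{Reconfiguring colorings of degenerate graphs \\ in an almost linear number of steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two proper $k$-colorings of a graph $G$ are adjacent in the reconfiguration graph $R_k(G)$ when they disagree at a single vertex. Cereceda conjectured that $R_k(G)$ has diameter $O(n^2)$ whenever $G$ is a $d$-degenerate graph with $n$ vertices and $k \geq d+2$. We prove that, for every $k \geq d+4$ and every $\epsilon>0$, the diameter is $O(n^{1+\epsilon})$. This confirms the conjecture for all but the two smallest values of $k$. The best earlier results needed $k \geq \frac32(d+1)$ for a quadratic bound and $k \geq 2d+2$ for a linear one.
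\end{abstract}

\section{Introduction}

All colorings in this paper are proper, and a \emph{$k$-coloring} takes its colors from $\{1, \dots, k\}$. A \emph{recoloring} turns one coloring into another by changing the color of one vertex. The \emph{reconfiguration graph} $R_k(G)$ is the graph on the $k$-colorings of $G$ whose edges are the recolorings.

A graph is \emph{$d$-degenerate} if its vertices can be ordered so that no vertex is preceded by more than $d$ of its neighbors. Dyer, Flaxman, Frieze and Vigoda \cite{dyer} showed that $R_k(G)$ is connected when $G$ is $d$-degenerate and $k \geq d+2$. The main problem about its diameter was posed by Cereceda \cite{cereceda} in 2007. Here and in the next conjecture, the implied constant may depend on $d$.

\begin{conjecture}\label{conj}
If $G$ is a $d$-degenerate graph with $n$ vertices and $k \geq d+2$, then $R_k(G)$ has diameter $O(n^2)$.
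\end{conjecture}

For $k=d+2$ the diameter can be quadratic, already for paths \cite{bonamy}. Bartier, Bousquet, Feghali, Heinrich, Moore and Pierron \cite{bartier} proposed that one more color brings it down to the smallest possible order.

\begin{conjecture}\label{conjlin}
If $G$ is a $d$-degenerate graph with $n$ vertices and $k \geq d+3$, then $R_k(G)$ has diameter $O(n)$.
\end{conjecture}

Bousquet and Perarnau \cite{perarnau} proved that the diameter is at most $(d+1)n$ for $k \geq 2d+2$. Bousquet and Heinrich \cite{heinrich} obtained $O(n^2)$ for $k \geq \frac32(d+1)$ and $O(n^{d+1})$ for every $k \geq d+2$. When $k-d$ is fixed, the exponent given by their method grows linearly with $d$; for $k=d+4$ it is $\lceil (d+1)/3\rceil$. Feghali \cite{feghali} showed that the diameter is linear up to a polylogarithmic factor if the maximum average degree of $G$ is at most $k-1-\epsilon$, and Zheng and Lu \cite{zheng} recently lowered the power of the logarithm when more colors are available. Since a $d$-degenerate graph can have average degree arbitrarily close to $2d$, these last two results need about $2d$ colors in general.

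We show that an almost linear bound holds under the degeneracy hypothesis alone, with only two colors more than are needed for connectivity.

\begin{theorem}\label{main}
For every integer $d \geq 0$ and every $\epsilon>0$ there is a constant $c$ such that, for every $k \geq d+4$ and every $d$-degenerate graph $G$ with $n$ vertices, $R_k(G)$ has diameter at most $cn^{1+\epsilon}$.
\end{theorem}

Thus, for all $k \geq d+4$, Conjecture \ref{conj} is true and Conjecture \ref{conjlin} is true up to a factor $n^{o(1)}$. Our argument also covers $k=d+3$ when the maximum degree is at most a small power of $n$ (Corollary \ref{cor}). It does not settle $k=d+3$ for general graphs, and it says nothing about $k=d+2$.

We in fact prove a statement about lists, which bounds the number of recolorings of each vertex. As usual, an \emph{$L$-coloring} gives each vertex $v$ a color from its list $L(v)$.

\begin{theorem}\label{list}
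For every integer $k\geq 3$ and every $\epsilon>0$ there are $c,\delta>0$ with the following property. Let $G$ be a graph on $\{1,\dots,n\}$, let $d^-(v)$ be the number of neighbors $u<v$ of $v$, and let $L(v) \subseteq \{1,\dots,k\}$ for each $v$. Suppose that
\begin{itemize}
\item[(i)] $|L(v)| \geq d^-(v)+4$ for every $v$, or
\item[(ii)] $|L(v)| \geq d^-(v)+3$ for every $v$, and $G$ has maximum degree at most $n^{\delta}$.
\end{itemize}
Then any $L$-coloring can be turned into any other, through $L$-colorings, with at most $cn^{\epsilon}$ recolorings of each vertex.
\end{theorem}

\section{The proof}

We take two ideas from Bousquet and Heinrich \cite{heinrich}, both of which also underlie \cite{feghali}. The first is to release the vertices from the last to the first, keeping the released part greedily colored. The second is to set aside the first color class of a greedy coloring, which leaves a list coloring problem with one color fewer. In \cite{heinrich} each release may disturb the entire released part, and this costs a factor $n$ for each color.

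To avoid that cost, we group the releases into nested blocks and confine the work for each block to a region around it. The region is bounded by a buffer in which each vertex gives up one color of its list. (Buffers of a different kind were used for chordal graphs by Bousquet and Bartier \cite{chordal}.) The difficulty is that buffers from different levels of the induction cross, so that their losses could add up. We arrange never to apply induction near a crossing: to change the coloring there, we first build a second buffer further out. This requires the crossings of the two buffers to be far apart, which vertices of large degree could prevent. We therefore give the vertices heights, and shape the buffers so that an edge with a large drop in height always leads deep into the region.

Fix integers $k \geq 3$ and $h \geq 1$. Constants implied by $O(\cdot)$ depend only on $k$ and $h$, and $n$ is assumed to be large in terms of $k$ and $h$. Let $G$ be a graph on $\{1,\dots,n\}$. If $u<v$ are adjacent, then $u$ is a \emph{parent} of $v$ and $v$ is a \emph{child} of $u$. We assume that each vertex has at most $k$ parents. A \emph{path} always goes from parent to child, and may consist of a single vertex.

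\begin{definition}
An \emph{instance} consists of an induced subgraph $H$ of $G$, a linearly ordered set $C$ of at most $k$ colors, and lists $L(v) \subseteq C$ for $v \in V(H)$. We denote the instance by $H$ as well, and its \emph{colorings} are its $L$-colorings. The \emph{slack} of $v$ is $|L(v)|$ minus the number of parents of $v$ in $H$. A coloring $\sigma$ \emph{skips} a color $c$ at $v$ if $c \in L(v)$, $c<\sigma(v)$ and no parent of $v$ in $H$ has color $c$. The \emph{margin} of $\sigma$ at $v$ is the slack of $v$ minus the number of colors skipped at $v$.
\end{definition}

If every slack is positive, then exactly one coloring skips nothing, namely the \emph{greedy} coloring. Counting the colors of $L(v)$ below $\sigma(v)$ gives the following.
\begin{equation}\label{last}
\parbox{0.85\textwidth}{If $\sigma$ has margin at least $j+1$ at $v$, then $\sigma(v)$ is not among the last $j$ colors of $C$.}
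\end{equation}

\begin{definition}
Let $H$ be an instance, and let $\sigma$ be an $L$-coloring of $H[S]$. To \emph{freeze} $S$ at $\sigma$ is to delete $S$ and to remove from the list of each remaining vertex the colors of its neighbors in $S$.
\end{definition}

The colorings of the new instance correspond to the colorings of $H$ that extend $\sigma$, and we identify the two. A color skipped in the new instance is also skipped in $H$. The slack of a vertex drops by at most the number of colors that leave its list and appear on none of its parents in $S$.

Put $w=4k$.

\begin{definition}
Let $\sigma$ be a coloring of an instance $H$ with colors $c_1<\dots<c_q$. Let $\varphi: V(H) \to \mathbb{Z}\cup\{\pm\infty\}$ satisfy $\varphi(v) \leq \varphi(u)+2$ whenever $u$ is a parent of $v$. We define
\[
S(\sigma,\varphi)=\bigcup_{i=1}^q \{v \in V(H) : \sigma(v)=c_i \text{ and } \varphi(v) \geq 4i\}.
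\]
\end{definition}

This set contains every vertex with $\varphi \geq w$ and no vertex with $\varphi<4$. Our first lemma shows that it can be frozen at little cost.

\begin{lemma}\label{pin}
With this notation, let $S=S(\sigma,\varphi)$.
\begin{itemize}
\item[(a)] Let $v \notin S$. Consider the colors of $L(v)$ that appear on no parent of $v$ in $S$, and either equal $c_1$ or appear on a child of $v$ in $S$. All but at most one of them are skipped at $v$.
\item[(b)] A vertex with $\varphi(v)<0$ has no child in $S$.
\item[(c)] If $v \in S$, then every parent $u$ of $v$ with $\sigma(u)<\sigma(v)$ is in $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (b) and (c) follow directly from the condition on $\varphi$. In (a) we may assume, by (b), that $\varphi(v)$ is finite. Let $i$ be the integer with $\varphi(v)-2<4i \leq \varphi(v)+2$. Every color $c_j$ under consideration has $j \leq \max(i,1)$. Suppose that $j<i$, so that $4j \leq \varphi(v)-2$. A parent of $v$ with color $c_j$ would be in $S$, so there is none. Moreover $c_j<\sigma(v)$, because $v \notin S$. Hence $c_j$ is skipped at $v$.
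\end{proof}

Next we fix some constants, all depending only on $k$ and $h$. Let
\[
T=5h+11, \qquad t_2=0, \qquad t_q=T(2t_{q-1}+3) \quad (3 \leq q \leq k), \qquad \theta=\frac{1}{ht_k}.
\]
Let $r_2=0$ and $\eta_2=\theta$, and for $3 \leq q \leq k$ let
\[
D_q=w+2r_{q-1}+2, \qquad \kappa_q=\Big\lceil \frac{11D_q}{\eta_{q-1}}\Big\rceil, \qquad r_q=TD_q+\kappa_q, \qquad \eta_q=\frac{1}{\kappa_q}.
\]
The numbers $t_q$ and $r_q$ increase with $q$, while $\eta_q$ decreases. Write $r=r_k$.

\begin{definition}
Given $y: V(G) \to [0,1]$, the \emph{descent} of a path from $u$ to $v$ is $y(u)-y(v)$. Let $\Gamma$ be the undirected graph on $V(G)$ in which distinct vertices $u,v$ are adjacent if they are the ends of a path of $G$ with at most $r$ edges and $|y(u)-y(v)| \leq \theta$. We call $y$ a \emph{height function} if
\begin{itemize}
\item $y(v) \leq y(u)+\log(2k)/\log(2n)$ whenever $u$ is a parent of $v$, and
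\item $\Gamma$ has maximum degree at most $4(r+1)(2k)^r n^{\theta}$.
\end{itemize}
\end{definition}

\begin{lemma}\label{height}
The graph $G$ has a height function. If $G$ has maximum degree at most $n^{\theta/r}$, then the zero function is a height function.
\end{lemma}

\begin{proof}
For $u=n,n-1,\dots,1$ define
\[
\omega(u)=1+\frac{1}{2k}\sum_{v \text{ child of } u}\omega(v).
\]
Since each vertex has at most $k$ parents, $\sum_u \omega(u) \leq n+\frac12\sum_u\omega(u)$, and so $1 \leq \omega(u) \leq 2n$. Let $y(u)=\log\omega(u)/\log(2n)$. The vertices that can be reached from $u$ by a path with $e$ edges have total weight at most $(2k)^e\omega(u)$. For $e=1$ this gives the first condition. It also shows that at most $(2k)^e(2n)^{\theta}$ of these vertices have height at least $y(u)-\theta$. At most $k^e$ paths with $e$ edges end at $u$. Summing over $e \leq r$ gives the second condition.

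If the maximum degree is at most $n^{\theta/r}$, then at most $rn^{\theta}$ other vertices lie within distance $r$ of any vertex of $G$, which proves the last assertion.
\end{proof}

From now on a height function $y$ is fixed, and $\dist$ denotes distance in $\Gamma$. The distance to the empty set is infinite. As $n$ is large, the first condition on $y$ has the following consequence.
\begin{equation}\label{adj}
\parbox{0.85\textwidth}{If a path from $u$ to $v$ has at most $r$ edges and descent at most $\theta$, then $\dist(u,v) \leq 1$.}
\end{equation}

\begin{definition}
Let $H$ be an induced subgraph of $G$, let $s: V(H) \to \mathbb{Z}$, and let $U \subseteq V(H)$. For $2 \leq q \leq k$, the triple $(H,s,U)$ is \emph{$q$-safe} if there are sets $J \subseteq X \subseteq V(H)$, called \emph{witnesses}, such that
\begin{itemize}
\item[(S1)] $s \geq 2$ on $J$, $s \geq 3$ on $X \setminus J$, and $s \geq 4$ outside $X$;
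\item[(S2)] every path of $H$ that has at most $r_q$ edges and ends in $X$ has descent at most $\eta_q$;
\item[(S3)] if a path of $H$ with at most $r_q$ edges starts in $U$ and ends at $x \in X$, then $\dist(x,J)>t_q$.
\end{itemize}
\end{definition}

One should think of $X$ as the union of the buffers created so far, of $J$ as their crossings, and of $U$ as the set whose colors have to change. The heart of the paper is the next lemma.

\begin{lemma}\label{key}
Let $2 \leq q \leq k$, let $H$ be an instance with $q$ colors and slack function $s$, and suppose that $(H,s,U)$ is $q$-safe. Let $\alpha$ and $\beta$ be colorings of $H$ that agree outside $U$ and skip no color outside $U$. Then $\alpha$ can be turned into $\beta$ with $O(n^{2q/h})$ recolorings of each vertex.
\end{lemma}

\begin{proof}
We use induction on $q$. If $q=2$, then $H$ has no edges by (S1), and one recoloring of each vertex suffices. So let $q \geq 3$, and let $X$ and $J$ be witnesses. We abbreviate
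\[
D=D_q, \qquad \kappa=\kappa_q, \qquad r'=r_{q-1}, \qquad t'=t_{q-1}, \qquad \eta'=\eta_{q-1}.
\]
For colorings $\sigma,\sigma'$ and a set $Z$ of vertices, we write $\sigma \sim_Z \sigma'$ if $\sigma$ can be turned into $\sigma'$ by recoloring only vertices of $Z$, each of them $O(n^{2(q-1)/h})$ times.

\medskip
\noindent\emph{Regions.} Let $\ell(v)=\lfloor \kappa y(v)\rfloor$, and give the edge from a parent $u$ to its child $v$ the \emph{length} $1+\ell(v)-\ell(u)$. Lengths may be negative. They are at most $2$, as $n$ is large. Two vertices $x,x' \in X$ are \emph{linked} if $\dist(x,x') \leq 2t'+2$. A function $\varphi: V(H) \to \mathbb{Z}\cup\{\infty\}$ is \emph{admissible} if
\begin{itemize}
\item[(A1)] $\varphi(v) \leq \varphi(u)+1+\ell(v)-\ell(u)$ whenever $u$ is a parent of $v$;
\item[(A2)] $\varphi(x') \leq \varphi(x)+D$ whenever $x$ and $x'$ are linked and $\varphi(x)<5D$;
\item[(A3)] $\varphi \geq -r_q$ everywhere, and $\varphi \geq 5D$ on $J$.
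\end{itemize}
Its \emph{region} is $Z(\varphi)=\{v : \varphi(v)<5D\}$. Admissibility is preserved by adding a nonnegative integer, and by taking the minimum of two admissible functions.

\medskip
\noindent\emph{Partly released colorings.} For an integer $p \geq 0$, a coloring of $H$ is \emph{at stage $p$} if it agrees with $\alpha$ on all vertices $v \leq p$. Let $\varphi$ be admissible. A coloring $\rho$ of $H$ \emph{fits} $(\varphi,p)$ if
\begin{itemize}
\item[(F1)] $\rho(v)=\alpha(v)$ for every $v \leq p$ with $\varphi(v) \geq 0$, and
\item[(F2)] $\rho$ skips no color at any $v>p$ with $0 \leq \varphi(v)<5D$.
\end{itemize}
In that case, freeze the vertices $v \leq p$ at $\alpha$ and the set $S(\rho,\varphi)$ at $\rho$. By (F1) and Lemma \ref{pin}(b), this partial coloring is well defined and proper. Every frozen child of a remaining vertex $v$ lies in $S(\rho,\varphi)$, and $\varphi(v)<w$. So, by (F2) and Lemma \ref{pin}(a,b), at most one color leaves $L(v)$ without appearing on a frozen parent of $v$, and none does if $\varphi(v)<0$. In particular all slacks remain positive. We color the remaining vertices greedily and denote the resulting coloring of $H$ by
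\[
[\rho,\varphi]_p.
\]
It is at stage $p$, it agrees with $\rho$ wherever $\varphi \geq w$, and it has the following properties, of which the second comes from Lemma \ref{pin}(c).
\begin{itemize}
\item[(P1)] At a vertex $v>p$ outside $S(\rho,\varphi)$ it skips at most one color, and none unless $0 \leq \varphi(v)<w$.
\item[(P2)] At a vertex of $S(\rho,\varphi)$ it skips only colors that $\rho$ skips there.
\end{itemize}

The lemma rests on three claims. They supply regions that overlap little, release one vertex, and merge two nested regions, respectively.

\begin{claim}\label{regions}
There is a function $f: V(H)\times V(H) \to \mathbb{Z}\cup\{\infty\}$, with $f(u,u) \leq 0$ for all $u$, such that
\begin{itemize}
\item[(a)] for every $W \subseteq U$ and every integer $g$ with $0 \leq g \leq (T-5)D$, the function $v \mapsto \min_{u \in W}f(u,v)-g$ is admissible;
\item[(b)] for every $v$, there are $O(n^{1/h})$ vertices $u$ with $f(u,v)<TD$.
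\end{itemize}
\end{claim}

\begin{claim}\label{release}
Let $\varphi$ be admissible, and let $p$ be a vertex with $\varphi(p)<0$. Let $\rho$ be a coloring at stage $p-1$ that skips no color at any vertex $v \geq p$ of $Z(\varphi)$. Then $\rho$ fits $(\varphi,p)$, and $[\rho,\varphi]_p \sim_{Z(\varphi)} \rho$.
\end{claim}

\begin{claim}\label{merge}
Let $\varphi$ and $\varphi'$ be admissible with $\varphi' \geq \varphi+5D$. Let $\rho$ fit both $(\varphi,p)$ and $(\varphi,p')$, and put $\rho'=[\rho,\varphi]_{p'}$. Suppose that $\varphi'(v)<0$ for every vertex $v$ with $p'<v \leq p$, and for every $v \in U$ with $p<v \leq p'$. Then $\rho'$ fits $(\varphi',p)$, and $[\rho',\varphi']_p \sim_{Z(\varphi)} [\rho,\varphi]_p$.
\end{claim}

We deduce the lemma before proving the claims. Let $m=\lceil n^{1/h}\rceil$. For $0 \leq j \leq h$, split $\{1,\dots,m^h\}$ into intervals of $m^j$ consecutive integers, called the \emph{blocks of level $j$}. For a block $I$ of level $j$ define
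\[
\varphi_I(v)=\min_{u \in U\cap I}f(u,v)-5D(j+1)-1,
\]
where an empty minimum is $\infty$. As $5D(h+1)+1 \leq (T-5)D$, this function is admissible. We have $\varphi_I<-5D$ on $U \cap I$, and $\varphi_{I'} \geq \varphi_I+5D$ for each block $I' \subseteq I$ of level $j-1$.

Let $I=(p_0,p_1]$ be a block, and let $\rho$ be a coloring at stage $p_1$ that skips no color at any vertex $v>p_1$ of $Z(\varphi_I)$. Since $\alpha$ skips no color outside $U$, the coloring $\rho$ fits $(\varphi_I,p)$ for all $p_0 \leq p \leq p_1$. Also $[\rho,\varphi_I]_{p_1}=\rho$, because the greedy coloring is the only one that skips nothing. We define recursively how to \emph{process} $I$, which means turning $\rho$ into $[\rho,\varphi_I]_{p_0}$.

Suppose that $I=\{p\}$ has level $0$. If $p \notin U$, then $\varphi_I=\infty$ everywhere and there is nothing to do. Otherwise let $\varphi'=\varphi_I+5D$ and $\rho'=[\rho,\varphi_I]_{p-1}$, and note that $\varphi'(p)<0$. Claim \ref{merge} with $p'=p-1$ takes us from $\rho$ to $[\rho',\varphi']_p$. On $Z(\varphi')$ we have $\varphi_I<0$, so by (P1) we may apply Claim \ref{release} to $\rho'$ and $\varphi'$. This takes us on to $\rho'$.

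Suppose that $I$ has level $j \geq 1$. We go through its $m$ blocks $I'=(p,p']$ of level $j-1$ from the last to the first. On reaching $I'$, the current coloring is $\rho'=[\rho,\varphi_I]_{p'}$. By (P1) it skips no color at any vertex $v>p'$ of $Z(\varphi_{I'})$, so we can process $I'$ and obtain $[\rho',\varphi_{I'}]_p$. Claim \ref{merge} then takes us to $[\rho,\varphi_I]_p$, as required for the next step.

Processing the block $I$ of level $h$ turns $\alpha$ into $[\alpha,\varphi_I]_0$. Apart from its recursive calls, each block $I'$ accounts for $O(m)$ applications of Claims \ref{release} and \ref{merge}, and these recolor only vertices of $Z(\varphi_{I'})$. If $v \in Z(\varphi_{I'})$, then $f(u,v)<TD$ for some $u \in I'$. By Claim \ref{regions}(b), this happens for $O(n^{1/h})$ blocks of each level. Hence $v$ is recolored
\[
O\big(n^{1/h}\cdot m\cdot n^{2(q-1)/h}\big)=O(n^{2q/h})
\]
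times. The same argument with $\beta$ in place of $\alpha$ turns $\beta$ into $[\beta,\varphi_I]_0$. These two colorings are equal, since $\alpha$ and $\beta$ agree wherever $\varphi_I \geq 0$. So the lemma follows from the claims.

\begin{proof}[Proof of Claim \ref{regions}]
A \emph{route} is a sequence $Q_0,\dots,Q_i$ of paths of $H$, with $i \leq T$, in which the last vertex of each path other than $Q_i$ is linked to the first vertex of the next. Its length is $iD$ plus the total length of its paths. Let $f(u,v)$ be the minimum length of a route from $u$ to $v$, or $\infty$ if there is none. Clearly $f(u,u) \leq 0$.

A path from $u$ to $v$ with $e$ edges has length $e+\ell(v)-\ell(u) \geq e-\kappa$. If $v \in X$, this length is nonnegative. Indeed, that is clear for $e=0$ and for $e>r_q \geq \kappa$, and in the remaining cases (S2) gives $\ell(u)-\ell(v) \leq 1$. All paths of a route, except perhaps the last, end in $X$. Therefore $f \geq -\kappa$, and a route $Q_0,\dots,Q_i$ of length less than $TD$ has these properties:
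\begin{itemize}
\item each of its paths has at most $TD+2\kappa$ edges;
\item if it ends in $X$, then $i<T$ and each of its paths has at most $TD+\kappa=r_q$ edges.
\end{itemize}

Let $\varphi$ be the function in (a). Appending an edge to a route gives (A1), and $\varphi \geq -\kappa-g \geq -r_q$. Let $x \in X$ with $\varphi(x)<5D$. A shortest route $Q_0,\dots,Q_i$ from $W$ to $x$ has length less than $TD$, so $i<T$. We may thus append, as a new path, any vertex linked to $x$, which gives (A2). By (S2) and \eqref{adj}, the ends of each $Q_j$ are at distance at most $1$ in $\Gamma$. Hence the last vertex of $Q_0$ is within distance $i(2t'+3) \leq t_q$ of $x$. By (S3) applied to $Q_0$, we have $x \notin J$. This proves (A3).

For (b), trace a route of length less than $TD$ backwards from $v$. There are $O(1)$ choices for each path, as every vertex has at most $k$ parents, and $O(n^{\theta(2t'+2)})$ choices for each link. Since $\theta(2t'+2)T \leq \theta t_q \leq 1/h$, the bound follows.
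\end{proof}

The other two claims need two subclaims. The first is the only place where the induction hypothesis is used. For a set $U'$ of vertices of an instance, let $N^+[U']$ consist of the vertices of $U'$ and their children in that instance.

\begin{subclaim}\label{fill}
Let $F$ be an instance with $q$ colors, the first of which is $c$. Let $\sigma$ and $\sigma'$ be colorings of $F$ that agree outside a set $U'$, and suppose that every vertex of color $c$ under $\sigma'$ has color $c$ under $\sigma$. Let $s_\sigma$ be the margin of $\sigma$. If $(F,s_\sigma,N^+[U'])$ is $(q-1)$-safe, then $\sigma' \sim_{V(F)} \sigma$.
\end{subclaim}

\begin{proof}
Let $K=\sigma^{-1}(c)$. Starting from $\sigma'$, give color $c$ to the vertices of $K$ one at a time. This is allowed, since $K$ is independent and $c$ appears nowhere else. The resulting coloring $\sigma''$ still agrees with $\sigma$ outside $U'$.

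Now delete $K$, and delete the color $c$ from the set of colors and from all lists. At each vertex outside $N^+[U']$, also delete from the list all colors that $\sigma$ skips there. If $v \notin K$ had $c$ in its list, then either $\sigma$ skips $c$ at $v$ or $v$ has a parent in $K$. So the new slack is at least $s_\sigma$. The restrictions of $\sigma$ and $\sigma''$ are colorings of the new instance, and outside $N^+[U']$ they agree and skip nothing. Safety is preserved when vertices are deleted and when $s$ is increased, so the induction hypothesis applies. The sequence it provides does not use $c$, and is therefore valid in $F$.
\end{proof}

Let $a$ and $z$ be the first and the last color of $H$. For an admissible function $\varphi$, put
\begin{gather*}
B_0=\{v : -5D \leq \varphi(v)<D\}, \qquad B_1=\{v : 2D \leq \varphi(v)<3D\},\\
B_2=\{v : 4D \leq \varphi(v)<5D\}, \qquad X^*=\{v \in Z(\varphi) : v \in X \text{ or } \varphi(v) \geq -5D\}.
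\end{gather*}
The lengths of the edges were chosen to ensure the following.
\begin{equation}\label{shield}
\parbox{0.85\textwidth}{Every path of $H[Z(\varphi)]$ that has at most $D$ edges and ends in $X^*$ has descent at most $\eta'$.}
\end{equation}
To see this, let the path go from $u$ to $v$. If $v \in X$, use (S2). Otherwise $\varphi(v) \geq -5D$, and (A1) gives $\ell(u)-\ell(v) \leq \varphi(u)-\varphi(v)+D \leq 11D-1$. Hence $y(u)-y(v) \leq 11D/\kappa \leq \eta'$.

Let $H_p$ be obtained from $H$ by freezing the vertices $v \leq p$ at $\alpha$. No remaining vertex has a frozen child, so the slack in $H_p$ is at least $s$. Call a coloring \emph{$(\varphi,p)$-tame} if it is at stage $p$ and, at each vertex $v>p$ of $Z(\varphi)$, it skips at most one color, and none unless $v \in B_0$. By (P1), (P2) and (F2), every coloring of the form $[\rho,\varphi]_p$ is $(\varphi,p)$-tame.

\begin{subclaim}\label{ring}
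Let $\varphi$ be admissible and let $\sigma$ be $(\varphi,p)$-tame. Let $F_1$ be obtained from $H_p$ by freezing $S(\sigma,\varphi-2D)$ at $\sigma$. Then $F_1$ has slack at least $2$ everywhere, and at least $3$ outside $B_1$. Choose any new order of the colors in which $z$ is first and $a$ is last, and let $\tau$ be the greedy coloring of $F_1$ for the new order, extended by $\sigma$. Then $\sigma \sim_{Z(\varphi)} \tau$.
\end{subclaim}

\begin{proof}
Throughout this proof, notions concerning $\sigma$ refer to the old order of the colors and notions concerning $\tau$ refer to the new one. Let $F_2$ be obtained from $H_p$ by freezing $S(\sigma,\varphi-4D)$ at $\sigma$. Then $V(F_1) \subseteq V(F_2) \subseteq Z(\varphi)$, and $F_1$ arises from $F_2$ by freezing further vertices at $\sigma$.

By (S1) and (A3), we have $s \geq 3$ on $Z(\varphi)$ and $s \geq 4$ outside $X$. Let $i \in \{1,2\}$. By Lemma \ref{pin}(a,b) and tameness, the slack in $F_i$ is at least $s-1$ on $B_i$ and at least $s$ elsewhere. This proves the first assertion. It also shows that
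\begin{equation}\label{margin}
\parbox{0.85\textwidth}{the margin of $\sigma$ in $F_i$ is at least $s-1$ on $B_0 \cup B_i$ and at least $s$ elsewhere.}
\end{equation}
By \eqref{last}, $\sigma$ does not use $z$ on $F_1$, and $\tau$ does not use $a$ on $F_1$. Put
\[
J_1=X\cap B_1\cap V(F_1), \qquad J_2=X\cap(B_0\cup B_2)\cap V(F_2).
\]
The values of $\varphi$ on $B_1$ differ by more than $D$ from those on $B_0 \cup B_2$, so (A2) gives
\begin{equation}\label{far}
\dist(J_1,J_2)>2t'+2.
\end{equation}

We shall construct an intermediate coloring $\mu$ that equals $\tau$ near $J_1$ and $\sigma$ near $J_2$. Let $Y$ be the set of vertices of $F_1$ from which some path of $F_1$ with at most $r'+1$ edges leads to a vertex $x \in X^*$ with $\dist(x,J_1) \leq t'$. In particular $J_1 \subseteq Y$. For $v \in V(F_1)$, let $w-\psi(v)$ be the least number of edges of a path of $F_1$ from $v$ to $Y$. Let $Y'=\{v : \psi(v) \geq 0\}$, and let $\chi(v)$ be the least number of edges of a path of $F_1$ from $Y'$ to $v$. These least numbers are $\infty$ when there is no such path. Both $\psi$ and $\chi$ increase by at most $1$ from parent to child. Finally, let $U'=\{v \in V(F_1) : \chi(v)<w\}$. We have the following.
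\begin{equation}\label{away}
\parbox{0.85\textwidth}{If a path of $F_2$ with at most $r'+1$ edges starts in $U'$ and ends at $x \in X^*$, then $\dist(x,J_2)>t'$.}
\end{equation}
Indeed, some vertex of $Y'$ is then the start of two paths of $F_2$, each with at most $w+r'+1 \leq D$ edges, one ending at $x$ and the other at a vertex $x_0 \in X^*$ with $\dist(x_0,J_1) \leq t'$. By \eqref{shield} and \eqref{adj} we have $\dist(x,x_0) \leq 2$, so \eqref{away} follows from \eqref{far}. In particular $U' \cap J_2=\emptyset$.

In the instance $F_1$, let $S_\tau=S(\tau,\psi)$ and $S_\sigma=S(\sigma,\chi)$. Then $Y \subseteq S_\tau$ and $V(F_1)\setminus U' \subseteq S_\sigma$. The vertices of $S_\tau$ and their parents have $\chi=0$, and their children have $\chi \leq 1$, whereas $\chi \geq 4$ on $S_\sigma$. So $S_\tau$ and $S_\sigma$ are disjoint and no edge joins them. Freeze $S_\tau$ at $\tau$ and $S_\sigma$ at $\sigma$, and remove $a$ and $z$ from all remaining lists.

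We check that each remaining vertex $v$ still has positive slack. As $v \in U'\setminus Y$, it lies in neither $J_1$ nor $J_2$. So by \eqref{margin} its slack in $F_1$ is at least $j+3$, where $j$ is the number of colors that $\sigma$ skips at $v$ in $F_1$. We count the colors that leave the list of $v$ without appearing on a parent in $S_\tau \cup S_\sigma$.
\begin{itemize}
\item If $\chi(v)=0$, then $v$ has no child in $S_\sigma$. Since $z$ is first in the new order and $\tau$ skips nothing, Lemma \ref{pin}(a) shows that there is at most one such color other than $a$.
\item If $\chi(v)>0$, then $v$ has no child in $S_\tau$. Since $a$ is first in the old order, Lemma \ref{pin}(a) shows that there are at most $j+1$ such colors other than $z$.
\end{itemize}
In both cases the slack stays positive, so the remaining vertices can be colored. Let $\mu$ be the resulting coloring of $F_1$, extended by $\sigma$. It agrees with $\sigma$ outside $U'$, and uses $a$ only where $\sigma$ does. It also agrees with $\tau$ on $Y$, and uses $z$ only where $\tau$ does.

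Apply Subclaim \ref{fill} in $F_2$, with the old order, to $\sigma$, $\mu$ and the set $U'$. The witnesses are $X^*\cap V(F_2)$ and $J_2$: conditions (S1), (S2) and (S3) follow from \eqref{margin}, \eqref{shield} and \eqref{away}, respectively. Thus $\mu \sim_{Z(\varphi)} \sigma$.

Next apply Subclaim \ref{fill} in $F_1$, with the new order, to $\tau$, $\mu$ and the set $V(F_1)\setminus Y$. The witnesses are $X^*\cap V(F_1)$ and $J_1$. Here (S1) holds because the margin of $\tau$ is the slack in $F_1$, (S2) follows from \eqref{shield}, and (S3) holds by the definition of $Y$. Thus $\mu \sim_{Z(\varphi)} \tau$.
\end{proof}

The coloring $\tau$ depends on $\sigma$ only through its values at vertices with $\varphi \geq D$. We record the consequence.
\begin{equation}\label{tame}
\parbox{0.85\textwidth}{If two $(\varphi,p)$-tame colorings $\sigma$ and $\sigma'$ agree wherever $\varphi \geq D$, then $\sigma \sim_{Z(\varphi)} \sigma'$.}
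\end{equation}

\begin{proof}[Proof of Claim \ref{release}]
That $\rho$ fits $(\varphi,p)$ is immediate. Let $\sigma=[\rho,\varphi]_p$ and $b=\rho(p)$. By \eqref{last} we have $b \neq z$, so there is an order of the colors in which $z$ is first, $a$ is last, and $b$ is one of the last two. Subclaim \ref{ring} gives an instance $F_1$ and a coloring $\tau$ with $\sigma \sim_{Z(\varphi)} \tau$.

The children of $p$ have $\varphi \leq 1$, so they lie in $F_1$ and have slack at least $3$ there. By \eqref{last}, none of them has color $b$ under $\tau$. On the parents of $p$, the colorings $\tau$, $\alpha$ and $\rho$ agree. We can therefore recolor $p$ to $b$, obtaining a coloring $\tau'$ at stage $p-1$. It agrees with $\rho$ outside $U'=\{p\}\cup V(F_1)$. Since $\tau$ does not use $a$ on $F_1$, the coloring $\tau'$ uses $a$ only where $\rho$ does.

Let $F$ be obtained from $H_{p-1}$ by freezing $S(\rho,\varphi-4D)$ at $\rho$. We have $\varphi<2D+w$ on $U'$, so $U' \subseteq V(F) \subseteq Z(\varphi)$. We apply Subclaim \ref{fill} in $F$, with the old order, to $\rho$, $\tau'$ and the set $U'$. The witnesses are $(X\cup B_2)\cap V(F)$ and $X\cap B_2\cap V(F)$. By Lemma \ref{pin}(a,b), the margin of $\rho$ in $F$ is at least $s-1$ on $B_2$ and at least $s$ elsewhere, which gives (S1). Condition (S2) follows from \eqref{shield}. For (S3), suppose that a path of $F$ with at most $r'+1$ edges leads from $U'$ to $x \in X\cup B_2$. Then
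\[
\varphi(x)<2D+w+2(r'+1)=3D.
\]
So $x \in X$, and by (A2) it is linked to no vertex of $X\cap B_2$. Hence (S3) holds, and $\tau' \sim_{Z(\varphi)} \rho$.
\end{proof}

\begin{proof}[Proof of Claim \ref{merge}]
We begin by locating the colors that $\rho'$ skips.
\begin{equation}\label{skips}
\parbox{0.85\textwidth}{If $v \in Z(\varphi)$, $v>p$ and $\varphi'(v) \geq 0$, then $\rho'$ skips at most one color at $v$, and none unless $0 \leq \varphi(v)<w$.}
\end{equation}
For $v>p'$ this follows from (P1), (P2) and (F2). For $v \leq p'$, the hypothesis gives $v \notin U$, and $\rho'$ agrees with $\alpha$ on $v$ and its parents, so nothing is skipped.

The idea is to slide the inner buffer until it is close to the outer one. For $0 \leq j \leq r_q$, let
\[
\varphi_j=\min(\varphi',\ \varphi+5D+j).
\]
These functions are admissible. They, and $\varphi'$ itself, lie between $\varphi+5D$ and $\varphi'$, so $\varphi<0$ on their regions. Hence $\rho'$ fits $(\varphi',p)$ and every $(\varphi_j,p)$: condition (F2) follows from \eqref{skips}, and (F1) holds because a vertex $v \leq p$ with $\varphi'(v) \geq 0$ satisfies $v \leq p'$. Put $\sigma_j=[\rho',\varphi_j]_p$. By (A3) we have $\varphi+5D+r_q \geq w$ everywhere, so $S(\rho',\varphi_{r_q})=S(\rho',\varphi')$ and $\sigma_{r_q}=[\rho',\varphi']_p$.

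Let $j<r_q$. The coloring $\sigma_j$ is $(\varphi_j,p)$-tame, and we claim that so is $\sigma_{j+1}$. Let $v>p$ lie in $Z(\varphi_j)$. If $v \in S(\rho',\varphi_{j+1})$, then $\sigma_{j+1}$ skips nothing at $v$, by (P2) and \eqref{skips}. Otherwise, by (P1), it skips at most one color at $v$, and only if $-1 \leq \varphi_j(v)<w$. This proves tameness. Both colorings agree with $\rho'$ wherever $\varphi_j \geq D$, so \eqref{tame} gives $\sigma_{j+1} \sim_{Z(\varphi)} \sigma_j$.

Finally, $\varphi_0=\varphi+5D$. Let $v>p$ lie in $Z(\varphi)$. By (P1), (P2) and \eqref{skips}, the coloring $\sigma_0$ skips at most one color at $v$, and only if $-5D \leq \varphi(v)<w$. So $\sigma_0$ is $(\varphi,p)$-tame. Both $\sigma_0$ and $[\rho,\varphi]_p$ agree with $\rho$ wherever $\varphi \geq D$, so \eqref{tame} gives $\sigma_0 \sim_{Z(\varphi)} [\rho,\varphi]_p$. We have used \eqref{tame} only $r_q+1=O(1)$ times, and the claim follows.
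\end{proof}

All three claims are now established, and with them Lemma \ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{list}]
Choose $h \geq 2k/\epsilon$, and let $\delta=\theta/r$. Each vertex has at most $k$ parents. By adding isolated vertices with list $\{1,\dots,k\}$ and enlarging $c$, we may assume that $n$ is large. Regard $G$ as an instance with $k$ colors and slack function $s$.

In case (i), take any height function given by Lemma \ref{height}. Then $(G,s,V(G))$ is $k$-safe, with witnesses $X=J=\emptyset$. In case (ii), take the zero height function. Every path then has descent $0$, so $(G,s,V(G))$ is $k$-safe, with witnesses $X=V(G)$ and $J=\emptyset$. In both cases Lemma \ref{key} with $U=V(G)$ joins any two $L$-colorings with $O(n^{2k/h})=O(n^{\epsilon})$ recolorings of each vertex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $k \geq 2d+2$ the diameter is at most $(d+1)n$ by \cite{perarnau}. For each of the finitely many remaining values of $k$, number the vertices so that $d^-(v) \leq d$ for all $v$, and apply Theorem \ref{list}(i) with every list equal to $\{1,\dots,k\}$.
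\end{proof}

Using Theorem \ref{list}(ii) instead, the same deduction saves one color when no degree is very large.

\begin{corollary}\label{cor}
For every integer $d \geq 0$ and every $\epsilon>0$ there are $c,\delta>0$ such that, for every $k \geq d+3$ and every $d$-degenerate graph $G$ with $n$ vertices and maximum degree at most $n^{\delta}$, $R_k(G)$ has diameter at most $cn^{1+\epsilon}$.
\end{corollary}

Here $d+3$ cannot be replaced by $d+2$, because $R_3(G)$ has quadratic diameter when $G$ is a path \cite{bonamy}.

\end{document}
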